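\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\sT}{{\mathsf T}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\al}{{\alpha}}
\newcommand{\ep}{{\epsilon}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}

\numberwithin{equation}{section}

\begin{document}
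\title{Entropy of the tropical octahedron equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hives are the natural initial data of the tropical octahedron equation. They count Littlewood-Richardson coefficients and encode tilings by squares and triangles. We compute their entropy per site for every positive mean Hessian, in terms of an explicit linear system built from two sine kernels. A scaling limit gives the surface tension of real hives, which governs large deviations in Horn's problem. In the symmetric case the answer is elementary: it proves the Widom-Kalugin formula for twelvefold square-triangle tilings, and gives the volume $6e^{-3/2}$ per site for real hives. The proof is a rigorous nested Bethe Ansatz.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The octahedron equation, or $A_\infty$ $T$-system,
\begin{equation}\label{Tsystem}
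T_{i,j,k+1}T_{i,j,k-1}=T_{i+1,j,k}T_{i-1,j,k}+T_{i,j+1,k}T_{i,j-1,k},
\end{equation}
is a discrete integrable system in $2+1$ dimensions. Two statistical models are attached to it. In the first, one picks at random a term in the expansion of a solution. In the second, one picks at random the solution itself.

The first is the dimer model, since $T_{i,j,k}$ is a dimer partition function \cite{SPY}. Di Francesco and Soto-Garrido \cite{DFSG} solved \eqref{Tsystem} for a family of toroidal initial data, and derived the arctic curves between the frozen, disordered and facet phases. Their picture has since been extended to general periodic and quasi-periodic weights \cite{BB,BdT,Bob}, and to other graphs \cite{BBG}. Behind all these limit shapes lies one explicit function, the entropy or surface tension of the model on a large torus \cite{CKP,KOS}.

The second model lives in the tropical limit of \eqref{Tsystem}. There the natural initial data are the {\it hives} of Knutson and Tao \cite{KT}, which the equation maps bijectively to other hives \cite{KTW,HK}. Integer hives count Littlewood-Richardson coefficients, and the volume of real hives gives the law of the spectrum of a sum of two random Hermitian matrices with prescribed spectra. Narayanan and Sheffield \cite{NS} proved a large deviation principle for real hives, in terms of a surface tension $\sigma$ defined on a large torus. The octahedron equation has been used to obtain concentration and limit theorems for GUE boundary data \cite{NST,Nar}. To our knowledge, however, no formula for $\sigma$ was available.

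Integer hives are also equivalent to puzzles \cite{KTW2}, and hence to tilings by squares and equilateral triangles \cite{Pur,ZJ}, a basic model of quasicrystals. Widom \cite{Wid} found a nested Bethe Ansatz for these tilings (see also \cite{dGN}). Kalugin \cite{Kal} solved it in the thermodynamic limit for the one-parameter family with hexagonal symmetry, where the roots are expected to fill two arcs with common endpoints. These derivations are not rigorous, and they do not cover the general three-parameter case.

In this paper we compute the entropy $\cS(s)$ of integer hives and the surface tension $\sigma(s)$ of real hives, for every positive mean Hessian $s=(s_1,s_2,s_3)$ (Theorems \ref{main} and \ref{realthm}). Both are expressed through the solution of an explicit linear system, given by a geometrically convergent series. For $s_1=s_2=s_3$ this system is solved in closed form (Corollary \ref{diag}). We obtain in particular
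$$
\sigma(1,1,1)=\frac32-\log 6,
$$
and a proof of the Widom-Kalugin value $\log 108-2\sqrt3\log(2+\sqrt3)$ for the entropy per vertex of square-triangle tilings at the twelvefold symmetric point.

Our Bethe equations are of Widom's type, and the idea of linearizing them through the differentials of the counting functions is Kalugin's. We identify the leading eigenvalue by continuation from a free limit, as is done for the six-vertex model \cite{YY,DKKMT}. The main obstacle is that the roots lie on unknown complex curves. Two facts overcome it. The Bethe equations are strongly monotone as long as a circle separates the two families of roots. A positivity property of the Hilbert transform then shows that such a circle exists throughout the sector $s_3<\min(s_1,s_2)$, and the symmetries of the lattice give the other sectors.

Here is the plan.

Section 2 defines hives and their entropy, introduces the linear system, and states the results.

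In Section 3 we rewrite toroidal hives as trajectories of a particle system, and express the leading eigenvalue of its transfer matrix through a pair of integral equations.

These equations are solved in Section 4, which completes the derivation of $\cS$.

Section 5 treats real hives and the symmetric case, and Section 6 discusses what remains open.

\section{T-system, hives and entropy}

\subsection{The tropical $T$-system}

Setting $T=e^{h/\hbar}$ in \eqref{Tsystem} and letting $\hbar\to0$ gives
\begin{equation}\label{tropical}
h_{i,j,k+1}+h_{i,j,k-1}=\max\big(h_{i+1,j,k}+h_{i-1,j,k},\ h_{i,j+1,k}+h_{i,j-1,k}\big),
\end{equation}
where the parity of $i+j+k$ is fixed. The planes $k\pm i\pm j={\rm const}$ carry triangular lattices. If four of them bound a tetrahedron, then \eqref{tropical} is a bijection between pairs of hives on the two lower faces and pairs of hives on the two upper faces \cite{KTW,HK}. The entropy of hives is therefore the density of states of these solutions. From now on we work in a single plane.

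We view $\Z^2$ as the triangular lattice whose edges of types $1,2,3$ are parallel to $(1,0)$, $(0,1)$, $(1,-1)$. Each edge $e$ is the short diagonal of a rhombus. For a function $h$ on $\Z^2$, let $\Delta h(e)$ be the sum of $h$ over the two ends of $e$, minus its sum over the two other vertices of the rhombus.

\begin{defn}
A hive is a function $h:\Z^2\to\Z$ with $\Delta h\geq0$, taken modulo affine functions. For a sublattice $\Lambda\subset\Z^2$ of finite index $|\Lambda|$, the hive is $\Lambda$-toroidal if $\Delta h$ is $\Lambda$-periodic. Its curvature $s=(s_1,s_2,s_3)$ lists the averages of $\Delta h$ over the edges of each type. We write $Z_\Lambda(s)$ for the number of $\Lambda$-toroidal hives of curvature $s$.
\end{defn}

A hive is determined by $\Delta h$. The functions of the form $\Delta h$ are characterized by two linear relations among the six edges at each vertex, which express that the hexagons of the dual honeycomb close up.

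\subsection{Entropy and surface tension}

Let $\ell(\Lambda)$ be the length of a shortest nonzero vector of $\Lambda$. For $\nu\geq2$, let $\Vol_\nu(s)$ be the volume of the polytope of functions $y:(\Z/\nu\Z)^2\to\R$ such that $y(0)=0$ and $\Delta y\geq-s_i$ on the edges of type $i$.

\begin{defn}
For $s\in(0,\infty)^3$, the entropy and the surface tension are
$$
\cS(s)=\limsup_{s'\to s,\ \ell(\Lambda)\to\infty}\frac{\log Z_\Lambda(s')}{|\Lambda|},
\qquad
\sigma(s)=-\limsup_{\nu\to\infty}\frac{\log\Vol_\nu(s)}{\nu^2},
$$
where $s'=s$ is allowed.
\end{defn}

The second upper limit is in fact a limit, and $\sigma$ is the surface tension of \cite{NS}. Both functions are symmetric in $s_1,s_2,s_3$, and $\cS$ is upper semicontinuous. The function $\sigma$ is nonincreasing in each variable and satisfies $\sigma(ts)=\sigma(s)-\log t$, so it is continuous.

\begin{lemma}\label{seam}
For $s$ in a bounded set, $\Lambda'\subset\Lambda$ and $\ell=\ell(\Lambda)\geq2$,
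$$
\frac{\log Z_{\Lambda'}(s)}{|\Lambda'|}\geq\frac{\log Z_\Lambda(s)}{|\Lambda|}-C\,\frac{\log\ell}{\ell}.
$$
\end{lemma}
\begin{proof}
Tile the plane by the parallelograms of a reduced basis of $\Lambda$. Call {\it seam} the set of edges within distance $3$ of their sides. Modulo $\Lambda$ it has $O(|\Lambda|/\ell)$ edges, on which $\Delta h$ takes nonnegative integer values of sum $O(|\Lambda|)$. So there are at most $\exp(C|\Lambda|\ell^{-1}\log\ell)$ possible restrictions of $\Delta h$ to the seam.

Keep the hives with the most frequent restriction. Now fill the $|\Lambda'|/|\Lambda|$ parallelograms of a $\Lambda'$-period independently, each with the values of $\Delta h$ of one of these hives. The relations at each vertex still hold, and the curvature is still $s$.
\end{proof}

\begin{lemma}\label{scaling}
If $s(t)/t\to s\in(0,\infty)^3$ as $t\to\infty$, then $\cS(s(t))-\log t\to-\sigma(s)$.
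\end{lemma}
\begin{proof}
It suffices to show that $-\sigma(s-3)\leq\cS(s)\leq-\sigma(s+3)$ when all $s_i>3$, where constants are added to each coordinate.

Let $s'=\lceil\nu s\rceil/\nu$. A sum of three concave functions of $j$, $i$ and $i+j$ provides a $\nu\Z^2$-toroidal hive $h_0$ of curvature $s'$, with $\Delta h_0>s_i-1$ on the edges of type $i$. For every $y$ in the polytope of $s-3$, the function $h_0+\lfloor y\rfloor$ is a hive. Hence $\Vol_\nu(s-3)\leq Z_{\nu\Z^2}(s')$, which gives the first inequality.

Conversely, a $\nu\Z^2$-toroidal hive of any curvature $s'$ is the sum of a fixed quadratic form, a linear form, and a periodic function $y$ with $y(0)=0$. The linear form takes at most $\nu^2$ values modulo integer forms. For each of them, the unit cubes $y+[0,1)^{\nu^2-1}$ are disjoint and lie in the polytope of $s'+2$. Thus $Z_{\nu\Z^2}(s')\leq\nu^2\Vol_\nu(s'+2)$. We conclude by Lemma \ref{seam}, with $\Lambda'=\nu\Z^2$ and $\nu$ a large multiple of $|\Lambda|$.
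\end{proof}

We shall use the polynomial
$$
D=1+s_1+s_2+s_3+s_1s_2+s_2s_3+s_3s_1,
$$
and the coordinates
\begin{equation}\label{coord}
m=\frac{1+s_3}{D},\qquad n=\frac{1+s_1+s_3}{D},\qquad J=\frac1D .
\end{equation}
The inverse change of variables is
\begin{equation}\label{inverse}
s_3=\frac mJ-1,\qquad s_1=\frac{n-m}{J},\qquad s_2=\frac{1-n-(n-m)s_3}{n}.
\end{equation}
Under the correspondence of \cite{KTW2,Pur,ZJ}, a toroidal hive becomes a periodic square-triangle tiling with $D$ vertices per site of the hive. The twelvefold symmetric point is $s_1=s_2=s_3=1/\sqrt3$. This correspondence is not used in the proofs.

\subsection{A linear system}

Set
$$
\kappa_\al(k)=\frac{\sin k\al}{\pi k},\qquad \kappa_\al(0)=\frac\al\pi,\qquad
\chi_\al(k)=\kappa_\al(k)-\frac\al\pi\cos k\al .
$$
Let $P=(\al,\beta,r)$ be a point of the cube $[0,\pi]^2\times[0,\infty]$. Given real {\it inputs} $(g_0,f_0)$, we look for square-summable sequences such that
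\begin{equation}\label{linear}
f_k=\sum_{j\geq0}\kappa_\beta(j+k)e^{-jr}g_j,\qquad
g_k=\sum_{j\geq0}\kappa_\al(j+k)e^{-jr}f_j\qquad(k\geq1).
\end{equation}
The {\it outputs} are the same sums at $k=0$:
\begin{equation}\label{outputs}
n=\sum_{j\geq0}\kappa_\beta(j)e^{-jr}g_j,\qquad m=\sum_{j\geq0}\kappa_\al(j)e^{-jr}f_j .
\end{equation}

\begin{lemma}\label{bounds}
The system \eqref{linear} has a unique solution, which depends continuously on $P$ in $\ell^2$. Its outputs are $n=ag_0+cf_0$ and $m=cg_0+bf_0$, for continuous functions $a,b,c$ of $P$. For $\al,\beta\in(0,\pi)$ we have
$$
\frac{2\beta}{3\pi}<a\leq\min\Big(1,\frac{4\beta}{3\pi}\Big),\qquad
\frac{2\al}{3\pi}<b\leq\min\Big(1,\frac{4\al}{3\pi}\Big),
$$
as well as $|c|\leq\frac16$ and $c^2<ab$.
\end{lemma}
\begin{proof}
We work in $\ell^2(\Z_{\geq1})$, with $E={\rm diag}(e^{-kr})$ and $H_\beta=(\kappa_\beta(j+k))_{j,k\geq1}$. Let $\one_\beta$ be the indicator of $[-\beta,\beta]$ on the circle. The Hankel matrix $H_\beta$ has the symbol $\one_\beta-\frac12$, so $\|H_\beta\|\leq\frac12$. By Parseval's identity, $\|\kappa_\beta\|^2=\frac12x(1-x)$ with $x=\beta/\pi$.

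The system is thus solved by a Neumann series of ratio at most $\frac14$. Its terms are continuous in $P$, because $E$, $H_\al$ and $H_\beta$ are strongly continuous. With $R=(1-H_\al EH_\beta E)^{-1}$ we find
\begin{equation}\label{abc}
a=\frac\beta\pi+\langle E\kappa_\beta,RH_\al E\kappa_\beta\rangle,\qquad c=\langle E\kappa_\beta,R\kappa_\al\rangle .
\end{equation}
Exchanging $\al$ and $\beta$ turns $a$ into $b$, and leaves $c$ unchanged by transposition. Finally $|a-x|\leq\frac13x(1-x)$ and $|c|\leq\frac43\|\kappa_\al\|\|\kappa_\beta\|$, which imply the stated bounds.
\end{proof}

For $\al,\beta\in(0,\pi)$, we define the curvature $s(P)$ by
\begin{equation}\label{sofP}
\begin{pmatrix}1+s_2+s_3&-s_3\\-s_3&1+s_1+s_3\end{pmatrix}=\begin{pmatrix}a&c\\c&b\end{pmatrix}^{-1}.
\end{equation}
The {\it distinguished solution} is the one with $g_0=1$ and $f_0=n$, that is $f_0=a/(1-c)$. The left side of \eqref{sofP} has determinant $D+s_3$. It follows that the outputs $m,n$ of the distinguished solution are those of \eqref{coord}, and that
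\begin{equation}\label{Jabc}
J=\frac{ab-c^2}{1-c}>0 .
\end{equation}
For the distinguished solution, we set
\begin{equation}\label{Sigma}
\Sigma(P)=s_3r+\sum_{k\geq1}\frac{e^{-kr}}{k}\left(Df_k\chi_\al(k)+\frac{f_k\cos k\al+s_3g_k\chi_\beta(k)}{n}\right).
\end{equation}
This is a continuous function on $(0,\pi)^2\times[0,\infty)$.

\subsection{Main results}

By symmetry we may assume that $s_3$ is the smallest coordinate. Let
$$
\cP=(0,\pi)^2\times(0,\infty),\qquad \cU=\{s:\ 0<s_3<\min(s_1,s_2)\}.
$$

\begin{thm}\label{main}
The map $P\mapsto s(P)$ is a bijection from $\cP$ onto $\cU$, and
$$\cS(s(P))=\Sigma(P)\qquad(P\in\cP).$$
If $0<s_3=\min(s_1,s_2)$, then $\cS(s)=\Sigma(P)$ for some $P\in(0,\pi)^2\times\{0\}$ with $s(P)=s$.
\end{thm}

For real hives, sums become integrals. Given $\al,\beta>0$, $r\geq0$ and inputs $(g_0,f_0)$, let $\mathsf f,\mathsf g\in L^2(0,\infty)$ solve
\begin{equation}\label{linearR}
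\begin{aligned}
\mathsf f(k)&=g_0\kappa_\beta(k)+\int_0^\infty\kappa_\beta(j+k)e^{-jr}\mathsf g(j)\,dj,\\
\mathsf g(k)&=f_0\kappa_\al(k)+\int_0^\infty\kappa_\al(j+k)e^{-jr}\mathsf f(j)\,dj .
\end{aligned}
\end{equation}
The Hankel operators again have norm at most $\frac12$, so the solution exists and is unique. Write $\mathsf f(0)=\mathsf ag_0+\mathsf cf_0$ and $\mathsf g(0)=\mathsf cg_0+\mathsf bf_0$.

\begin{thm}\label{realthm}
Let $0<s_3\leq\min(s_1,s_2)$ and $A=s_1s_2+s_2s_3+s_3s_1$. There exist $\al,\beta>0$ and $r\geq0$ such that
\begin{equation}\label{sofPR}
\begin{pmatrix}\mathsf a&\mathsf c\\\mathsf c&\mathsf b\end{pmatrix}=\begin{pmatrix}s_2+s_3&-s_3\\-s_3&s_1+s_3\end{pmatrix}^{-1}.
\end{equation}
For any such triple, and the solution $\mathsf f,\mathsf g$ with inputs $(1,0)$,
$$
-\sigma(s)=s_3r+\int_0^\infty\left\{e^{-kr}\left(A\,\mathsf f(k)\chi_\al(k)+\frac{\mathsf f(k)\cos k\al+s_3\mathsf g(k)\chi_\beta(k)}{\mathsf a}\right)-e^{-k}\right\}\frac{dk}k .
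$$
\end{thm}

\begin{cor}\label{diag}
For a real number $s>0$ and $D=3s^2+3s+1$,
\begin{align*}
\cS(s,s,s)={}&2D\log(4D^3)-3s^2\log s-3(s+1)^2\log(s+1)\\
&-3(2s+1)^2\log(2s+1)-(3s+1)^2\log(3s+1)\\
&-(3s+2)^2\log(3s+2).
\end{align*}
In particular $\cS/D=\log108-2\sqrt3\log(2+\sqrt3)$ at $s=1/\sqrt3$, and $\sigma(1,1,1)=\frac32-\log6$.
\end{cor}

\section{Toroidal hives I: the transfer matrix}

\subsection{Particle formulation}

Fix integers $0<M<N<L$, and let $m=M/L$, $n=N/L$. A {\it state} $(x,I)$ has two parts. The first is a strictly increasing sequence of integer positions $x_i$ with $x_{i+N}=x_i+L$, taken up to a common translation. The second is a set $I\subset\Z/N\Z$ of $M$ particles, each of which carries a token.

In one step, each token either {\it stays}, and pushes its particle one unit to the right, or {\it hops} from particle $i$ to particle $i+1$. The step is allowed if afterwards no two tokens share a particle and no two particles share a position. Each hop has weight $\zeta>0$.

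Let $\sT(\zeta)$ be the resulting finite transfer matrix, and $\rho(\zeta)$ its spectral radius. In a closed trajectory, each of the $N$ bonds $(i,i+1)$ is crossed by the same number $W$ of hops. Hence
$$
\tr\sT(\zeta)^K=\sum_{W=0}^KY_{K,W}\,\zeta^{NW},
$$
where $Y_{K,W}$ counts closed trajectories with $K$ steps and $NW$ hops. It follows that $\log\rho$ is a convex and $M$-Lipschitz function of $\log\zeta$.

\begin{lemma}\label{bijection}
Let $W\geq1$, and let $\Lambda$ be generated by $(N,-M)$ and $(0,W)$. Let $s$ be given by \eqref{inverse} with $J=NW/(KL)$. Then $Z_\Lambda(s)\leq Y_{K,W}\leq KZ_\Lambda(s)$.
\end{lemma}
\begin{proof}
Lift a closed trajectory to all times and all $i\in\Z$. Number the tokens so that $j+1$ is just behind $j$. Let $t(i,j)$ be the step at which token $j$ leaves particle $i$, and $X(i,j)$ the position of that particle at that step. Counting the steps at which the token stays gives
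\begin{equation}\label{compat}
X(i,j)-X(i,j-1)=t(i,j)-t(i-1,j)-1\geq0 .
\end{equation}
The exclusion rule for tokens reads
\begin{equation}\label{excl1}
t(i,j)-t(i+1,j-1)\geq0 .
\end{equation}
The gap $x_{i+1}-x_i$ cannot increase while a token stays on $i$, and cannot decrease otherwise. So it only needs to be checked at the steps $t(i,j)$, when particle $i+1$ is at $X(i+1,j-1)$. The exclusion rule for particles thus reads
\begin{equation}\label{excl2}
X(i+1,j-1)-X(i,j)-1\geq0 .
\end{equation}

The equality in \eqref{compat} says exactly that there is a function $h$ with
$$
X(i,j)=i-h(i,j)+h(i-1,j),\qquad t(i,j)=i+j-h(i,j)+h(i,j-1).
$$
The left sides of \eqref{excl1}, \eqref{excl2} and \eqref{compat} are then the values of $\Delta h$ on the edges of types $1$, $2$ and $3$. The mean increments of $(X,t)$ are $(1+s_2+s_3,\,1+s_3)$ in the direction $i$, and $(s_3,\,1+s_1+s_3)$ in the direction $j$.

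The trajectory has the required periods if and only if $h$ is $\Lambda$-toroidal, $(X,t)$ increases by $(L,0)$ along $(N,-M)$, and $t$ increases by $K$ along $(0,W)$. These three numerical conditions are equivalent to \eqref{coord}. Normalizing $t(0,0)=0$, we see that $Z_\Lambda(s)$ counts the closed trajectories with a hop from $0$ to $1$ at step $0$. By invariance under time shifts, $Z_\Lambda(s)=\frac WKY_{K,W}$.
\end{proof}

\subsection{Bethe Ansatz}

Write $I=\{i_1<\dots<i_M\}\subset\{1,\dots,N\}$. For complex numbers $\mu_1,\dots,\mu_M$ and $\xi_1,\dots,\xi_N$, define
$$
\Psi(x,I)=\sum_{\tau\in S_N}{\rm sgn}(\tau)\prod_{l=1}^N\xi_{\tau(l)}^{x_l}\ \det_{1\leq j,k\leq M}\varphi^\tau_j(i_k),
\qquad
\varphi^\tau_j(i)=\prod_{l<i}\frac{\mu_j-\xi_{\tau(l)}}{\zeta}.
$$

\begin{lemma}\label{bethe}
Assume that $\prod_l\xi_l=1$ and that, for some constant $\omega\neq0$ and all $j,l$,
\begin{equation}\label{BAE}
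\prod_{l'}(\mu_j-\xi_{l'})=(-1)^{M-1}\zeta^N,\qquad \xi_l^L=\omega\prod_{j'}(\mu_{j'}-\xi_l).
\end{equation}
Then $\sT(\zeta)\Psi=\big(\prod_j\mu_j\big)\Psi$.
\end{lemma}
\begin{proof}
The condition $\prod\xi_l=1$ makes $\Psi$ translation invariant. We have
$$
\mu_j\varphi_j^\tau(i)=\xi_{\tau(i)}\varphi_j^\tau(i)+\zeta\varphi_j^\tau(i+1),\qquad
\varphi_j^\tau(N+1)=(-1)^{M-1}\varphi_j^\tau(1).
$$
Expanding the determinant, we write $(\prod\mu_j)\Psi(x,I)$ as the weighted sum of $\Psi(x',I')$ over all steps that respect the exclusion of tokens. It remains to see that the terms with $x'_i=x'_{i+1}$ vanish. In such a step a token stayed on $i$ and none stayed on $i+1$, so that $i+1\notin I'$.

If $i<N$, the determinant is then symmetric in $\xi_{\tau(i)}$ and $\xi_{\tau(i+1)}$, and the terms cancel in pairs. If $i=N$, then $x'_N=x'_1+L$ and $1\notin I'$. The summand depends on $\xi=\xi_{\tau(1)}$ and $\xi'=\xi_{\tau(N)}$ only through $(\xi\xi')^{x'_1}\xi'^L\prod_j(\mu_j-\xi)$. This is symmetric by \eqref{BAE}, and the terms cancel again.
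\end{proof}

We now put \eqref{BAE} in logarithmic form, in a way that includes the limit $L\to\infty$. Let $0<m<n<1$ and $\ep\geq0$. The unknowns are two complex functions $u,v\in L^\infty[-\frac12,\frac12]$. We write $\langle\cdot\rangle$ for the integral over this interval. On the convex open set
$$
\Omega_\ep=\{(u,v):\ \ep\exp(\sup\re v-\inf\re u)<1\},
$$
we define, with the principal logarithm,
\begin{align*}
\cB_1(\theta)&=u(\theta)+\int\log\big(1-\ep e^{v(\theta')-u(\theta)}\big)d\theta',\\
\cB_2(\theta)&=v(\theta)-m\int\log\big(1-\ep e^{v(\theta)-u(\theta')}\big)d\theta'.
\end{align*}
The equations are
\begin{equation}\label{logBAE}
\cB_1=2\pi\ii\,\frac mn\,\vartheta_1,\qquad \cB_2=2\pi\ii\,n\,\vartheta_2 .
\end{equation}
In the {\it continuum equations}, $\vartheta_1(\theta)=\vartheta_2(\theta)=\theta$. In the {\it finite equations}, we cut the interval into $M$ equal parts for $\vartheta_1$ and $N$ equal parts for $\vartheta_2$, and $\vartheta_i(\theta)$ is the midpoint of the part containing $\theta$.

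\begin{lemma}\label{monotone}
The map $\cB=(\cB_1,\cB_2)$ is injective on $\Omega_\ep$, and its derivative is everywhere invertible on $L^\infty\times L^\infty$.
\end{lemma}
\begin{proof}
Let $z=\ep e^{v(\theta')-u(\theta)}$ and $k=z/(1-z)$. Since $|z|<1$, we have $\re k>-\frac12$. For a variation $(\delta u,\delta v)$, with $L^2$ norms,
$$
m\langle\overline{\delta u}\,\delta\cB_1\rangle+\langle\overline{\delta v}\,\delta\cB_2\rangle
=m\|\delta u\|^2+\|\delta v\|^2+m\iint k\,|\delta u(\theta)-\delta v(\theta')|^2d\theta\,d\theta' .
$$
By the Cauchy-Schwarz inequality, $m(\|\delta u\|+\|\delta v\|)^2\leq(1+m)(m\|\delta u\|^2+\|\delta v\|^2)$. So the real part is at least $\frac{1-m}2(m\|\delta u\|^2+\|\delta v\|^2)$.

Integrating along a segment proves injectivity, and the Lax-Milgram lemma proves invertibility on $L^2$. The derivative is the sum of a multiplication by bounded functions of real part at least $\frac12$ and of integral operators with bounded kernels. Its inverse therefore preserves $L^\infty$.
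\end{proof}

By uniqueness, a solution of either version of \eqref{logBAE} satisfies $u(-\theta)=\overline{u(\theta)}$ and $v(-\theta)=\overline{v(\theta)}$. For $\ep>0$ we may thus define the real numbers
\begin{equation}\label{zetaE}
\log\zeta=-\log\ep-\langle v\rangle,\qquad \cE=m\big(\log\zeta+\langle u\rangle\big).
\end{equation}
A solution of the finite equations is invariant under rearrangements of each part, again by uniqueness. So it is a pair of step functions, with values $u_j$ and $v_l$. Exponentiating $N\cB_1$ and $L\cB_2$ shows that
$$\mu_j=\zeta e^{u_j},\qquad \xi_l=e^{v_l-\langle v\rangle}$$
satisfy the assumptions of Lemma \ref{bethe}. The eigenvalue is $e^{L\cE}$.

\subsection{The leading eigenvalue}

\begin{defn}
The triple $(m,n,\ep)$ is admissible if the continuum equations have a solution in $\Omega_{\ep'}$ for every $\ep'\in[0,\ep]$.
\end{defn}

For $\ep=0$ the map $\cB$ is the identity. By Lemma \ref{monotone}, the implicit function theorem and the compactness of $[0,\ep]$, the admissible triples form an open subset of $\{0<m<n<1,\ \ep\geq0\}$. On this set the solution is real analytic in $(m,n,\ep)$.

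\begin{prop}\label{leading}
Let $(m,n,\ep)$ be admissible, with $m,n$ rational and $\ep>0$. Let $\zeta,\cE$ be given by the continuum solution. Then $L^{-1}\log\rho(\zeta)\to\cE$ as $L\to\infty$ with $M=mL$ and $N=nL$.
\end{prop}
\begin{proof}
The right sides of the finite and continuum equations differ by $O(1/L)$ in $L^\infty$. So for large $L$ the finite equations have a solution for all $\ep'\in[0,\ep]$. It is analytic in $\ep'$, and converges to the continuum solution as $L\to\infty$. Let $\zeta_L,\cE_L$ be the corresponding values of \eqref{zetaE}. Since $\log\rho$ is $M$-Lipschitz, it suffices to prove that
\begin{equation}\label{PF}
\rho(\zeta_L(\ep'))=e^{L\cE_L(\ep')}\qquad(0<\ep'\leq\ep).
\end{equation}

Fix $L$ and let $\ep'\to0$. Then $u_j\to\frac{2\pi\ii}N(j-\frac{M+1}2)$ and $v_l\to\frac{2\pi\ii}L(l-\frac{N+1}2)$, while $\varphi_j^\tau(i)$ tends to the $(i-1)$-th power of $\lim e^{u_j}$. So $\Psi$ tends to a product of two Vandermonde determinants, which is a nonzero constant times
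$$
\prod_{l<l'}\sin\frac{\pi(x_{l'}-x_l)}L\ \prod_{k<k'}\sin\frac{\pi(i_{k'}-i_k)}N>0 .
$$
Divide by this constant and take the real part. For small $\ep'$ we obtain a strictly positive right eigenvector with eigenvalue $e^{L\cE_L}$.

The reflection $x_i\mapsto-x_{-i}$, $I\mapsto-I$ reverses steps and preserves their weights. It conjugates $\sT$ to its transpose, so there is also a strictly positive left eigenvector. Multiplying the entries of $\sT$ by the two eigenvectors gives a circulation, hence every allowed step lies on a cycle. Thus $\sT$ is a direct sum of irreducible blocks, and this decomposition does not depend on $\zeta$.

For small $\ep'$, each block has spectral radius $e^{L\cE_L}$. The spectral radius of an irreducible block is a simple eigenvalue, so it is analytic in $\zeta>0$. The equality therefore extends to all $\ep'\in(0,\ep]$, which proves \eqref{PF}.
\end{proof}

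\section{Toroidal hives II: exact solution}

\subsection{Positivity}

To a solution of \eqref{linear} with $r<\infty$, we attach the functions
$$
f(w)=\sum_{k\geq0}f_ke^{-kw}\quad(\re w>0),\qquad g(w)=\sum_{k\geq0}g_ke^{k(w-r)}\quad(\re w<r).
$$
The system \eqref{linear} then reads
\begin{equation}\label{contour}
f_k=\frac1{2\pi\ii}\int_{-\ii\beta}^{\ii\beta}e^{kw}g(w)\,dw,\qquad
g_k=\frac1{2\pi\ii}\int_{r-\ii\al}^{r+\ii\al}e^{-k(w-r)}f(w)\,dw
\end{equation}
for $k\geq1$. The same integrals at $k=0$ are the outputs $n$ and $m$.

\begin{lemma}\label{positive}
Let $\al,\beta\in(0,\pi)$ and $0\leq r<\infty$.
\begin{enumerate}
\item The distinguished solution satisfies $0<m<n<1$, $\re f\geq n/2$ and $\re g\geq1-m/2$. Moreover $\im f\leq0$ and $\im g\geq0$ when $0\leq\im w\leq\pi$.
\item We have $s_1\geq s_3$, with equality if and only if $r=0$ and $\beta\leq\al$. Likewise $s_2\geq s_3$, with equality if and only if $r=0$ and $\al\leq\beta$.
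\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cH$ be the Hilbert transform on the circle, with multiplier $-\ii\,{\rm sgn}(k)$ and kernel $\frac1{2\pi}\cot\frac{\theta-\theta'}2$. Let $\Pi$ be the Poisson convolution, with multiplier $e^{-r|k|}$. Set
$$\cC_\beta=\tfrac12(\cH\one_\beta-\one_\beta\cH).$$
This operator has norm at most $\frac12$ on $L^2$, and it exchanges even and odd functions. Acting on even functions restricted to $(0,\pi)$, its kernel is
$$
\frac{\sin\theta}{2\pi}\cdot\frac{\one_\beta(\theta')-\one_\beta(\theta)}{\cos\theta'-\cos\theta}\ \geq\ 0 .
$$
On odd functions the kernel is the same, with $\sin\theta'$ in place of $\sin\theta$. Call an even or odd function {\it positive} if it is nonnegative on $(0,\pi)$. Then $\cC_\al$, $\cC_\beta$ and $\Pi$ all preserve positivity.

Consider the boundary values $f^\circ(\theta)=f(\ii\theta)$ and $g^\circ(\theta)=g(r+\ii\theta)$. Their real parts are even and their imaginary parts are odd. By \eqref{contour}, $f^\circ-f_0$ is the projection of $\one_\beta\Pi g^\circ$ on the negative Fourier modes, so that
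$$f^\circ-f_0=\tfrac12(1-\ii\cH)\one_\beta\Pi g^\circ-\tfrac n2 .$$
Now use $\Pi g^\circ=g_0+\ii\cH\Pi g^\circ$, and argue in the same way for $g^\circ$. We get
\begin{equation}\label{commutator}
f^\circ=f_0-\frac n2+\frac{g_0}2\one_\beta-\ii\,\cC_\beta\Pi g^\circ,\qquad
g^\circ=g_0-\frac m2+\frac{f_0}2\one_\al+\ii\,\cC_\al\Pi f^\circ .
\end{equation}
In particular $-\im f^\circ=\cC_\beta\Pi\re g^\circ$, and
\begin{equation}\label{neumann}
\re g^\circ=\sum_{j\geq0}(\cC_\al\Pi\,\cC_\beta\Pi)^j\Big(g_0-\frac m2+\frac{f_0}2\one_\al\Big).
\end{equation}
Similarly $\im g^\circ=\cC_\al\Pi\re f^\circ$, and $\re f^\circ$ is given by the analogous series applied to $f_0-\frac n2+\frac{g_0}2\one_\beta$.

(1) By Lemma \ref{bounds}, $0<n\leq\frac65$ and $m=c+bn<2$. So both series start from positive functions. This gives the four inequalities for the boundary values, and they extend to the half-planes by Poisson convolution. Now $n$ is the mean of $\one_\beta\Pi\re g^\circ$, while the strictly positive function $\Pi\re g^\circ$ has mean $1$. Hence $0<n<1$. In the same way $0<m<f_0=n$.

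(2) By \eqref{sofP},
$$s_1-s_3=\frac{\Theta}{ab-c^2},\qquad \Theta=a(1-b)-c(2-c).$$
Take the inputs $f_0=1$ and $g_0=-(1-b)/(2-c)$. They give $g_0-m/2=-\frac12$ and $n=-\Theta/(2-c)$. By \eqref{neumann}, $\re g^\circ\leq-\frac12(1-\one_\al)$. So $n<0$ and $\Theta>0$, if $r>0$ or $\beta>\al$.

Assume now $r=0$ and $\beta\leq\al$. The operator $\cC_\beta$ sends functions supported outside $[-\al,\al]$ to functions supported in $[-\beta,\beta]$. The operator $\cC_\al$ sends the latter back to functions supported outside $[-\al,\al]$. Thus every term of \eqref{neumann} vanishes on $[-\beta,\beta]$, and $\Theta=0$. The statement on $s_2$ follows by exchanging $\al$ and $\beta$.
\end{proof}

\subsection{The Bethe roots}

For $\ep>0$, choose real numbers $p,q$ with $\ep=e^{q-p/n}$, and set $\hat u=u+p/n$, $\hat v=v+q$. Changing this choice translates $\hat u$ and $\hat v$ by a common real constant. Define
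\begin{equation}\label{FG}
F(w)=nw+n\big\langle\log(1-e^{\hat v-w})\big\rangle,\qquad G(w)=w-m\big\langle\log(1-e^{w-\hat u})\big\rangle .
\end{equation}
The continuum equations become
\begin{equation}\label{counting}
F(\hat u(\theta))=p+2\pi\ii m\theta,\qquad G(\hat v(\theta))=q+2\pi\ii n\theta,
\end{equation}
with the constraint $\sup\re\hat v<\inf\re\hat u$. The formulas \eqref{zetaE} become
\begin{equation}\label{zetaE2}
\log\zeta=\frac pn-\langle\hat v\rangle,\qquad \cE=m\big(\langle\hat u\rangle-\langle\hat v\rangle\big).
\end{equation}
For the distinguished solution at $P$, define $\ep(P)$ by
\begin{equation}\label{epsP}
-\log\ep(P)=r-\sum_{k\geq1}\frac{e^{-kr}}k\Big(\frac{f_k\cos k\al}n+g_k\cos k\beta\Big).
\end{equation}
This is continuous in $P$, and $r+\log\ep(P)$ is bounded as long as $n$ is bounded below. We call $(m,n,\ep(P))$ the {\it triple of} $P$.

\begin{lemma}\label{roots}
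\begin{enumerate}
\item For $P\in\cP$, the continuum equations have a solution at the triple of $P$. For a suitable choice of $p,q$, it satisfies $F'=f$, $G'=g$, $\hat u(\frac12)=r+\ii\al$ and $\hat v(\frac12)=\ii\beta$.
\item Every admissible triple with $\ep>0$ is the triple of a unique $P\in\cP$, which depends continuously on it.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We first define $F$ and $G$ as the primitives
$$
F(w)=nw-\sum_{k\geq1}\frac{f_k}ke^{-kw},\qquad G(w)=w+\sum_{k\geq1}\frac{g_k}ke^{k(w-r)} .
$$
Let $p=\re F(r+\ii\al)$ and $q=\re G(\ii\beta)$. Then $e^{q-p/n}=\ep(P)$.

Since $\im f\leq0$ for $0\leq\im w\leq\pi$, we have $\re F(r+\ii y)\leq p$ for $|y|\leq\al$. Since $\re f\geq n/2$, there is a unique $x(y)\geq r$ with $\re F(x(y)+\ii y)=p$. This defines an analytic arc from $r-\ii\al$ to $r+\ii\al$, contained in $\re w\geq r$. Along it, $\im F$ has derivative $|f|^2/\re f>0$ with respect to $y$, and it runs from $-\pi m$ to $\pi m$ by \eqref{contour}. We parametrize the arc as $\hat u(\theta)$ according to \eqref{counting}.

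In the same way, $\im g\geq0$ gives $\re G(\ii y)\geq q$ for $|y|\leq\beta$. We obtain an arc $\hat v(\theta)$ from $-\ii\beta$ to $\ii\beta$, contained in $\re w\leq0$.

On these arcs we have
\begin{equation}\label{measure}
m\,d\theta=\frac{f(\hat u)\,d\hat u}{2\pi\ii},\qquad n\,d\theta=\frac{g(\hat v)\,d\hat v}{2\pi\ii}.
\end{equation}
By Cauchy's theorem and \eqref{contour}, $n\langle e^{k\hat v}\rangle=f_k$ and $m\langle e^{-k(\hat u-r)}\rangle=g_k$ for $k\geq1$. Hence $F$ and $G$ coincide with the functions \eqref{FG}, and we have a solution.

(2) Start from a solution of \eqref{counting}. On the half-planes $\re w>\sup\re\hat v$ and $\re w<\inf\re\hat u$ respectively, the functions \eqref{FG} satisfy $\re F'\geq n/2$ and $\re G'\geq1-m/2$. So they are injective there, and \eqref{counting} shows that $\hat u,\hat v$ are analytic in $\theta$. Choose $p,q$ so that $\hat v(\frac12)=\ii\beta$ is purely imaginary, and write $\hat u(\frac12)=r+\ii\al$, where $r>0$.

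The relations \eqref{measure} hold with $f=F'$ and $g=G'$. Straightening the contours gives \eqref{contour}, with inputs $(1,n)$ and outputs $n,m$. The numbers $\al,\beta$ are continuous in $\ep$, and equal $\pi m/n$ and $\pi n$ at $\ep=0$. They cannot reach $0$ or $\pi$, because
\begin{equation}\label{faces}
\begin{aligned}
\beta=0&\ \Rightarrow\ n=0,&\qquad \beta=\pi&\ \Rightarrow\ n=1,\\
\al=0&\ \Rightarrow\ m=0,& \al=\pi&\ \Rightarrow\ m=n .
\end{aligned}
\end{equation}
So $P\in\cP$, and $(f,g)$ is its distinguished solution. Evaluating \eqref{counting} at $\theta=\frac12$ gives $\ep=\ep(P)$. Finally $P$ is unique: by (1) it can be read off the solution, which is unique by Lemma \ref{monotone}.
\end{proof}

\begin{lemma}\label{legendre}
For fixed $m,n$ and admissible $\ep>0$, we have $d\zeta/d\ep<0$ and
$$
\frac{d\cE}{d\log\zeta}=J,\qquad \frac\cE J-\log\zeta=\Sigma(P),
$$
where $P$ is given by Lemma \ref{roots}, and $J=J(P)$ by \eqref{Jabc}.
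\end{lemma}
\begin{proof}
Let $\delta$ be the derivative with respect to $p$ at fixed $q$, so that $\delta\log\ep=-1/n$. Set $\tilde f=\delta F-1$ and $\tilde g=\delta G$. Differentiating \eqref{counting} gives
$$f(\hat u)\,\delta\hat u=-\tilde f(\hat u),\qquad g(\hat v)\,\delta\hat v=-\tilde g(\hat v).$$
Differentiating \eqref{FG} and using \eqref{measure}, we then find
\begin{align*}
\delta F(w)&=\sum_{k\geq1}\frac{e^{-kw}}{2\pi\ii}\int_{-\ii\beta}^{\ii\beta}e^{kw'}\tilde g(w')\,dw',\\
\delta G(w)&=\sum_{k\geq1}\frac{e^{kw}}{2\pi\ii}\int_{r-\ii\al}^{r+\ii\al}e^{-kw'}\tilde f(w')\,dw'.
\end{align*}
So $(\tilde f,\tilde g)$ solves \eqref{contour} with inputs $(0,-1)$. Its outputs are $-n\langle\delta\hat v\rangle=-c$ and $-m\langle\delta\hat u\rangle=-b$. By \eqref{zetaE2},
$$
\delta\log\zeta=\frac{1-c}n>0,\qquad \delta\cE=\frac{bn-mc}n=\frac{ab-c^2}n .
$$
The ratio of these two numbers is $J$.

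Next let $U=m\langle\hat u\rangle$ and $V=n\langle\hat v\rangle$. By \eqref{measure}, they are the integrals of $wf(w)/(2\pi\ii)$ and $wg(w)/(2\pi\ii)$ over the two segments of \eqref{contour}. Therefore
\begin{equation}\label{UVp}
\begin{gathered}
U=mr+\sum_{k\geq1}\frac{e^{-kr}}kf_k\chi_\al(k),\qquad V=-\sum_{k\geq1}\frac{e^{-kr}}kg_k\chi_\beta(k),\\
p=nr-\sum_{k\geq1}\frac{e^{-kr}}kf_k\cos k\al .
\end{gathered}
\end{equation}
Since $Dm=1+s_3$, the formulas \eqref{zetaE2} give
\begin{equation}\label{SUV}
D\cE-\log\zeta=DU-\frac{s_3V+p}n=\Sigma(P). \qedhere
\end{equation}
\end{proof}

\subsection{The range of the parameters}

For $0<m<n<1$, let
$$
J_*(m,n)=\max\Big(2m-n,\ \frac{m(2n-m)}{1+n-m}\Big)\in(0,m).
$$
By \eqref{inverse}, $\min(s_1,s_2)-s_3$ has the sign of $J-J_*$ whenever $J>0$. In the coordinates \eqref{coord}, the sector is therefore
$$\cU=\{0<m<n<1,\ J_*<J<m\}.$$
Lemma \ref{positive} says that $J(P)>J_*$ if $r>0$, and $J(P)=J_*$ if $r=0$.

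\begin{prop}\label{range}
The triple of every $P\in\cP$ is admissible. For fixed $m,n$, the admissible values of $\ep$ form a bounded interval $[0,\ep_*)$. Along it $J$ decreases strictly from $m$ to $J_*$, and $r\to0$ as $\ep\to\ep_*$. Consequently $P\mapsto s(P)$ is a bijection from $\cP$ onto $\cU$.
\end{prop}
\begin{proof}
We use repeatedly that $m,n$ are continuous on the closed cube. By \eqref{faces}, a limit point of parameters whose $(m,n)$ converge inside $\{0<m<n<1\}$ has $\al,\beta\in(0,\pi)$.

Fix $m,n$. By \eqref{epsP}, $\ep_*$ is finite. As $\ep\to0$ we have $r\to\infty$, so $c\to0$, $s_3\to0$ and $J\to m$. Let $P^*$ be a limit point of $P$ as $\ep\to\ep_*$. Its coordinate $r$ is finite, by \eqref{epsP}. If it were positive, Lemma \ref{roots}(1) would make $\ep_*$ admissible, although the admissible set is open. Hence $r\to0$ and $J\to J_*$.

For rational $m,n$, Proposition \ref{leading} shows that $\cE$ is convex in $\log\zeta$. So $J$ is nonincreasing in $\ep$ by Lemma \ref{legendre}. By continuity this holds for all $m,n$. Being analytic and not constant, $J$ is strictly decreasing.

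It remains to prove the first assertion. The set of $P\in\cP$ with an admissible triple is open and nonempty. Since $\cP$ is connected, it suffices to show that this set is closed. Let $P_j\to P\in\cP$, where the triples $(m_j,n_j,\ep_j)$ are admissible, and let $0<\ep'<\ep(P)$. For large $j$, the triple $(m_j,n_j,\ep')$ belongs to some $P'_j$, and $J(P'_j)\geq J(P_j)$.

A limit point $P'$ of the $P'_j$ has the triple $(m,n,\ep')$, and $J(P')\geq J(P)>J_*$. So its coordinate $r$ is positive, and $P'\in\cP$. By Lemma \ref{roots}(1), there is a solution at $(m,n,\ep')$. There is also one at $\ep(P)$ itself, so the triple of $P$ is admissible.
\end{proof}

\subsection{Entropy: exact derivation}

We now prove Theorem \ref{main}. The first assertion is in Proposition \ref{range}.

\subsubsection{Upper bound}
Let $s\in(0,\infty)^3$ have coordinates $(m,n,J)$ with $0<m<n<1$, and let $\ep>0$ be admissible for $m,n$. We claim that
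\begin{equation}\label{upper}
\cS(s)\leq\frac{\cE}J-\log\zeta ,
\end{equation}
where $\cE,\zeta$ are evaluated at $(m,n,\ep)$.

Take $\Lambda$ and $s'$ with $Z_\Lambda(s')>0$ and $s'$ close to $s$. The coordinates $(m',n',J')$ of $s'$ are rational, and $(m',n',\ep)$ is admissible. Let $\cE',\zeta'$ be the values at this triple. For all sufficiently divisible $L$ and $K$, the numbers $M=m'L$, $N=n'L$ and $W=J'KL/N$ are integers, and $(N,-M)$, $(0,W)$ generate a sublattice $\Lambda'$ of $\Lambda$. By Lemma \ref{bijection},
$$
Z_{\Lambda'}(s')\,\zeta'^{NW}\leq\tr\sT(\zeta')^K\leq\dim\sT\cdot\rho(\zeta')^K .
$$
Take logarithms and divide by $|\Lambda'|=NW=J'KL$. Let $K\to\infty$, and then $L\to\infty$. Lemma \ref{seam} and Proposition \ref{leading} give
$$
\frac{\log Z_\Lambda(s')}{|\Lambda|}\leq\frac{\cE'}{J'}-\log\zeta'+C\,\frac{\log\ell(\Lambda)}{\ell(\Lambda)} .
$$
This proves \eqref{upper}. For $s=s(P)$ and $\ep=\ep(P)$, Lemma \ref{legendre} turns it into $\cS(s(P))\leq\Sigma(P)$.

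\subsubsection{Lower bound}
Assume first that $m,n$ are rational at $P\in\cP$, and let $\zeta,\cE,J$ be the values at $P$. For fixed $L$, let $K\to\infty$ along a sequence such that $K^{-1}\log\tr\sT(\zeta)^K\to\log\rho(\zeta)$. Choose $W$ with
\begin{equation}\label{dominant}
Y_{K,W}\,\zeta^{NW}\geq\frac{\tr\sT(\zeta)^K}{K+1}.
\end{equation}
Let $J'$ be any limit point of $NW/(KL)$ as $K\to\infty$ and then $L\to\infty$. We also have $Y_{K,W}\zeta'^{NW}\leq\tr\sT(\zeta')^K$ for every $\zeta'$. Viewing $\cE$ as a function of $\zeta$, Proposition \ref{leading} yields
$$\cE(\zeta')\geq\cE(\zeta)+J'\log(\zeta'/\zeta)$$
for all $\zeta'$ near $\zeta$. By Lemma \ref{legendre}, $J'=J$.

In particular $W\to\infty$. The lattices of Lemma \ref{bijection} satisfy $\ell(\Lambda)\geq\min(N,W)$, and the curvatures tend to $s(P)$. So \eqref{dominant} gives
$$\cS(s(P))\geq\frac\cE J-\log\zeta=\Sigma(P).$$
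Points with rational $m,n$ are dense in $\cP$, by Lemma \ref{roots}(2) and Proposition \ref{range}. As $\cS$ is upper semicontinuous, the bound holds on all of $\cP$.

\subsubsection{The walls}
Let $0<s_3=\min(s_1,s_2)$, so that $0<m<n<1$ and $J=J_*$. Let $\ep\to\ep_*$ along a sequence for which $P$ converges. Its limit $P^*$ has $r=0$ and $s(P^*)=s$. The values of $\cE$ stay bounded, by \eqref{zetaE2} and \eqref{UVp}. So \eqref{upper} gives $\cS(s)\leq\Sigma(P^*)$ in the limit. Upper semicontinuity gives the opposite inequality. This completes the proof of Theorem \ref{main}. \qed

\section{Real hives and the symmetric case}

\subsection{The surface tension}

We prove Theorem \ref{realthm}. Consider points $P_t=(\al_t,\beta_t,r_t)\in\cP$ with $tP_t\to(\al,\beta,r)$ as $t\to\infty$, where $\al,\beta>0$ and $r\geq0$. Represent a sequence $(f_k)_{k\geq1}$ by the step function $k\mapsto tf_{\lceil tk\rceil}$ on $(0,\infty)$.

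We have $t\kappa_{\beta_t}(k)=\kappa_{t\beta_t}(k/t)$. So the vectors $\kappa_{\al_t},\kappa_{\beta_t}$ converge in $L^2$ to $\kappa_\al,\kappa_\beta$. The operators $E,H_{\al_t},H_{\beta_t}$ converge strongly to their continuous analogues: they are uniformly bounded, and dominated convergence applies to bounded functions of compact support. By the Neumann series, the solutions of \eqref{linear} converge in $L^2$ to those of \eqref{linearR}. Moreover $t(a,b,c)\to(\mathsf a,\mathsf b,\mathsf c)$.

\subsubsection{Existence of the parameters}
Choose $s(t)\in\cU$ with $s(t)/t\to s$, and let $P_t$ be the corresponding points of $\cP$. By \eqref{sofP}, $ta$, $tb$ and $tc$ have positive limits. By Lemma \ref{bounds}, $t\al_t$ and $t\beta_t$ are bounded above and below. By \eqref{abc},
$$c\leq\tfrac43\|E\kappa_{\beta_t}\|\,\|\kappa_{\al_t}\|=O\big(t^{-3/2}r_t^{-1/2}\big),$$
so $tr_t$ is bounded. Any limit point of $tP_t$ satisfies \eqref{sofPR}.

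\subsubsection{The formula}
Let $(\al,\beta,r)$ satisfy \eqref{sofPR}, and choose $P_t\in\cP$ with $tP_t\to(\al,\beta,r)$. Then $s(P_t)/t\to s$, $D/t^2\to A$ and $tn\to\mathsf a$. The inputs $(1,n)$ of the distinguished solution tend to $(1,0)$. By Lemma \ref{scaling} and Theorem \ref{main},
$$-\sigma(s)=\lim_{t\to\infty}\Big(\Sigma(P_t)-\sum_{k\geq1}\frac{e^{-k/t}}k\Big).$$
We combine the two series and split them at $k=\eta t$, for a small $\eta>0$. The part $k>\eta t$ converges to the integral of the theorem over $(\eta,\infty)$. Indeed the step functions converge in $L^2$, the functions $t\chi_{\al_t}$ and $t\chi_{\beta_t}$ are uniformly bounded, and $1/k\in L^2(\eta,\infty)$.

For the other part, note that $(f_k)_{k\geq1}$ and $(g_k)_{k\geq1}$ have norm $O(t^{-1/2})$. So the integrals of $|g|$ and $|f|$ over the segments of \eqref{contour} are $O(1/t)$. For $1\leq k\leq t$ we deduce
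$$f_k=n+O(k/t^2),\qquad g_k=O(1/t),\qquad \chi_{\al_t}(k),\ \chi_{\beta_t}(k)=O(k^2/t^3).$$
The bracket in \eqref{Sigma} is then $1+O(k/t)$, and the part $k\leq\eta t$ contributes $O(\eta)$. Letting $\eta\to0$ finishes the proof. \qed

\begin{example}
As a check, let $\beta\to0$ with $\al,r>0$ fixed. Then $s_2\to\infty$, so one family of inequalities disappears and hives become Gelfand-Tsetlin patterns. To leading order $\mathsf f(k)=\mathsf a=\beta/\pi$, $s_1+s_3=\pi/\al$ and $s_3=\al^{-1}\arctan(\al/r)$. The integral is elementary, and gives $-\sigma=1-\frac12\log(\al^2+r^2)$. Thus
$$
e^{-\sigma(s_1,\infty,s_3)}=\frac e\pi(s_1+s_3)\sin\frac{\pi s_3}{s_1+s_3},
$$
which is the known surface tension of the bead model \cite{Sun}.
\end{example}

\subsection{The symmetric case}

We prove Corollary \ref{diag}. By Theorem \ref{main} and Lemma \ref{positive}(2), we have $\cS(s,s,s)=\Sigma(P)$ for some $P=(\al,\al,0)$. The diagonalization of the jump below follows Kalugin \cite{Kal}.

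In the variable $x=e^w$, with $y=e^{\ii\theta}$, the distinguished solution satisfies
\begin{equation}\label{cauchy}
f(x)=\frac1{2\pi}\int_{-\al}^\al\frac{x\,g_{\rm in}(y)}{x-y}\,d\theta,\qquad
g(x)=1+\frac1{2\pi}\int_{-\al}^\al\frac{x\,f_{\rm out}(y)}{y-x}\,d\theta .
\end{equation}
The subscripts denote boundary values from inside and outside the unit circle. These formulas continue $f$ and $g$ to the complement of the arc $|\theta|\leq\al$ in the Riemann sphere. They give $f(0)=0$, $g(0)=1$, $f(\infty)=n$, $g(\infty)=1-m$, and the jumps
$$f_{\rm out}=f_{\rm in}+g_{\rm in},\qquad g_{\rm out}=-f_{\rm in}.$$

The map $x=\sin3\psi/\sin(3\psi-\al)$ sends the strip $|\re\psi-\frac\al6|<\frac\pi6$ conformally onto this complement. The points $x=0,\infty$ correspond to $\psi=0,\frac\al3$, and $\psi_{\rm out}=\psi_{\rm in}+\frac\pi3$. The functions
$$
f=\frac2{\sqrt3}\sin\psi,\qquad g=\frac2{\sqrt3}\sin\Big(\frac\pi3-\psi\Big)
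$$
have the required jumps and values at $x=0$. They are $O(|x-e^{\pm\ii\al}|^{-1/6})$ at the endpoints, so their boundary values are in $L^2$ and they satisfy \eqref{cauchy}. By uniqueness they form the distinguished solution. Since $2s+1=n/(2m-n)$, we get
\begin{equation}\label{alphas}
\cot\frac\al6=\sqrt3\,(2s+1).
\end{equation}

It remains to evaluate $U,V,p$ in \eqref{UVp} and \eqref{SUV}. For $\phi=f$ or $g$, let $[\phi]_0$ and $[\phi]_\infty$ be the limits of $\re\int_{e^{\ii\al}}^x\phi\,dx/x$ as $x\to0$ and $x\to\infty$, after removal of the multiple of $\log|x|$. By \eqref{cauchy}, primitives of $f\,dx/x$ and $g\,dx/x$ are
$$\frac1{2\pi}\int_{-\al}^\al\log(x-y)\,g_{\rm in}\,d\theta,\qquad \log x-\frac1{2\pi}\int_{-\al}^\al\log(y-x)\,f_{\rm out}\,d\theta .$$
Following them along the negative axis, we find
$$
p=-[f]_\infty,\qquad V=[f]_0-[f]_\infty,\qquad U=[g]_\infty-[g]_0 .
$$
We now view $\phi$ as a function of $\psi$. The form $\phi\,dx/x$ is antiperiodic under $\psi\to\psi+\pi$ and decays as $\im\psi\to\pm\infty$. It is thus determined by its poles:
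$$
\phi\,\frac{dx}x=\sum_{j=-1}^1\left(\frac{\phi(\frac{j\pi}3)}{\sin(\psi-\frac{j\pi}3)}-\frac{\phi(\frac{\al+j\pi}3)}{\sin(\psi-\frac{\al+j\pi}3)}\right)d\psi .
$$
The primitive $\log|\tan(\psi/2)|$ of $1/\sin\psi$ vanishes as $\im\psi\to\pm\infty$. Using \eqref{alphas}, set
\begin{gather*}
\lambda=\log\frac{\sin\al}{6\sqrt3}=\log\frac{s(s+1)(2s+1)(3s+1)(3s+2)}{4D^3},\\
\lambda_0=\log\tan\frac\al6=-\log\big(\sqrt3(2s+1)\big),\\
\lambda_+=\log\tan\frac{\pi+\al}6=\log\frac{\sqrt3(s+1)}{3s+1},\qquad
\lambda_-=\log\tan\frac{\pi-\al}6=\log\frac{\sqrt3\,s}{3s+2}.
\end{gather*}
Then
\begin{align*}
[\phi]_0&=\phi(0)\lambda-\phi(\tfrac\al3)\lambda_0-\phi(\tfrac{\al+\pi}3)\lambda_+-\phi(\tfrac{\al-\pi}3)\lambda_-,\\
[\phi]_\infty&=-\phi(\tfrac\al3)\lambda+\phi(0)\lambda_0+\phi(-\tfrac\pi3)\lambda_++\phi(\tfrac\pi3)\lambda_- ,
\end{align*}
and therefore
\begin{align*}
p&=n\lambda+\lambda_+-\lambda_-,\\
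V&=n(\lambda-\lambda_0)-(n-m)\lambda_+-m\lambda_-,\\
U&=(2-m)(\lambda_0-\lambda)+(1-n)\lambda_++(1+n-m)\lambda_- .
\end{align*}
Substituting $m=(s+1)/D$ and $n=(2s+1)/D$ in \eqref{SUV}, we arrive at
$$
\cS(s,s,s)=-2D\lambda+(2D-1)\lambda_0+(3s^2-1)\lambda_++(3s^2+6s+2)\lambda_- .
$$
Collecting the logarithms gives the formula of the corollary.

At $s=1/\sqrt3$ we have $D=2+\sqrt3$, $(1+\sqrt3)^2=2D$ and $1+D^2=4D$. The formula reduces to $D(\log108-2\sqrt3\log D)$. As $s\to\infty$ it equals $\log(6s)-\frac32+o(1)$, and Lemma \ref{scaling} gives $\sigma(1,1,1)$. \qed

\section{Conclusion and discussion}

\subsection{Summary and perspectives}

We have determined the entropy of toroidal hives for all positive curvatures, in both the integer and the real case. The Bethe roots fill two arcs, and their endpoints $r\pm\ii\al$ and $\pm\ii\beta$ parametrize the sector $s_3<\min(s_1,s_2)$. The walls of the sector are reached when the four endpoints lie on a common circle in the variable $e^w$. The symmetric case is the one where the endpoints coincide in pairs.

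In general, $(f,g)$ has unipotent monodromy around each of the four endpoints. We therefore expect the dependence of $\cS$ on their cross-ratio to be governed by the sixth Painlev\'e equation. It would also be natural to try the positivity argument of Lemma \ref{positive} on other tiling models solved by a nested Bethe Ansatz.

\subsection{Hives and arctic curves}

Theorem \ref{realthm} makes explicit the surface tension that enters the variational problem of \cite{NS}. For the tropical equation \eqref{tropical}, it plays the role that the formulas of \cite{CKP,KOS} play for dimers.

We have not solved this variational problem, and we have not proved that $\sigma$ is strictly convex. The Euler-Lagrange equation is of order four, and we expect the two complex endpoints to be its Riemann invariants. Integrating it would give the limit shapes and arctic curves of random hives, the tropical counterpart of the curves of \cite{DFSG}.

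\end{document}
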